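\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\co}{\colon}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mer}{\mathbf{m}}
\newcommand{\lon}{\mathbf{l}}
\newcommand{\mand}{\quad \text{and} \quad}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\title[Torus bundles on which all TQFTs agree]{Torus bundles on which all TQFTs in characteristic zero agree}
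\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2013, Funar found non-homeomorphic torus bundles which have the same Turaev--Viro invariants for all spherical fusion categories. This left open whether topological quantum field theories (TQFTs) subject only to Atiyah's axioms separate closed 3-manifolds. We prove that, in characteristic zero, they do not: every 3-dimensional TQFT takes equal values on two torus bundles whose monodromies are conjugate modulo every integer. The theory is not assumed to be unitary, semisimple, or extended. The proof evaluates surgery diagrams on a pair of structural morphisms which can be carried to the symmetric monoidal category of modules over a finite ring.
\end{abstract}

\maketitle

\section{Introduction}

Since the early days of quantum topology, and in particular since Kuperberg's work \cite{Ku} on involutory Hopf algebras, it has been asked how far quantum invariants go towards classifying 3-manifolds. A general form of the question is the following. Given two non-homeomorphic closed oriented 3-manifolds, is there a TQFT in the sense of Atiyah \cite{At} which takes different values on them? In dimension~4, null vectors of the universal pairing produce manifolds that no unitary TQFT separates~\cite{FKN}. Calegari, Freedman, and Walker \cite{CFW} proved that this obstruction is absent in dimension~3 (see \cite{Fu2} for a survey, and \cite{Re,GR,No} for non-detection results in other dimensions). The strongest negative result known to us in dimension~3 is due to Funar~\cite{Fu1}: there are non-homeomorphic torus bundles with the same Turaev--Viro invariants for all spherical fusion categories. It rests on the congruence subgroup theorem of Ng and Schauenburg \cite{NS}, which is proved inside such a category. An arbitrary TQFT comes with no such category, and its representation of $\SL_2(\Z)$ is not known to have finite image.

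In this paper, we answer the question in the negative for all TQFTs with values in vector spaces over a field of characteristic zero. We show that such a theory cannot distinguish two torus bundles whose monodromies are conjugate in $\SL_2(\Z/n\Z)$ for every $n$ (see Theorem~\ref{thm-main}). The manifolds do not depend on the theory. For instance, the torus bundles with monodromies
\begin{equation}\label{eq-pair}
\mat{1}{4}{25}{101} \mand \mat{1}{100}{1}{101}
\end{equation}
have non-isomorphic fundamental groups, and every complex TQFT takes the same value on both. There are arbitrarily large families of this kind, in every dimension at least three (see Corollary~\ref{cor-main}).

Kashaev and Virelizier \cite{KV} observed that the tensor that Kuperberg attaches to a diagram makes sense in any symmetric monoidal category, and it may be closed off with any morphisms satisfying a few identities. We evaluate surgery diagrams in torus bundles on \emph{filling pairs}, which resemble their good pairs. There is no reason for a whole TQFT to admit a reduction to a finite ring, but its filling pair does. After reduction, many non-trivial surgeries become invisible. We use them to turn a torus bundle into a graph manifold which fibers over the circle in a new direction. The invariant of this manifold is a sum of roots of unity, and passing to a cyclic covering acts on it by Galois conjugation (see Theorem~\ref{thm-galois}). This symmetry forces a congruence property (see Theorem~\ref{thm-cong}).

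Several ideas are borrowed. Galois conjugation of traces of rotations is the mechanism behind the congruence theorems of \cite{SZ,NS}. Surgeries invisible to quantum invariants were studied by Lackenby \cite{La} and Gilmer \cite{Gi}. Reduction to finite rings goes back to Malcev, and residual finiteness is applied to TQFTs in \cite{GR}. Conjugation by $\mathrm{diag}(1,\kappa)$ is a known test for congruence subgroups (see \cite{CDT}), and our use of Dirichlet's theorem is modeled on the solution of the congruence subgroup problem for $\SL_3(\Z)$ in \cite{BLS,Me}.

Section~\ref{sec-prelim} contains the required facts on the modular group and on TQFTs. In Section~\ref{sec-chains}, we define chain diagrams, their 3-manifolds, and their tensors. In Section~\ref{sec-main}, we state the three theorems and deduce the first from the other two. Theorems~\ref{thm-galois} and~\ref{thm-cong} are proved in Sections~\ref{sec-galois} and~\ref{sec-cong}, respectively.

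\section{Algebraic preliminaries}\label{sec-prelim}

\subsection{Conventions}
All manifolds are smooth, compact, and oriented. We denote by $(e_1,e_2)$ the standard basis of $\Z^2$ and identify $\Z^2$ with the first homology group of the torus $\T=\R^2/\Z^2$. The group $\Gamma=\SL_2(\Z)$ acts on $\T$ and is generated by
$$
U=\mat{1}{1}{0}{1} \mand L=\mat{1}{0}{1}{1}.
$$
For $N\geq 1$, let $\Gamma(N)$ be the kernel of $\Gamma\to\SL_2(\Z/N\Z)$ and let $E(N)$ be the normal subgroup of $\Gamma$ generated by $U^N$. Since $L$ is conjugate to $U^{-1}$, we have $L^N\in E(N)$. For a prime $\kappa$ and $A=\smat{a}{b}{c}{d}\in\Gamma$ with $\kappa$ dividing $c$, we set
$$
A^{[\kappa]}=g_\kappa^{-1}Ag_\kappa=\mat{a}{\kappa b}{c/\kappa}{d}\in\Gamma \quad\text{where}\quad g_\kappa=\mat{1}{0}{0}{\kappa}.
$$

\subsection{Transvections}
For a primitive vector $h\in\Z^2$ and $x\in\Q$, define $t_h(x)\in\SL_2(\Q)$ by
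$$
t_h(x)v=v-x\det(h,v)\,h .
$$
Note that $t_h(x)t_h(y)=t_h(x+y)$.

\begin{lemma}\label{lem-factor}
Let $f_1,f_2\in\Z^2$ with $\det(f_1,f_2)=1$, let $q\geq 2$, and let $A\in\Gamma(q^2)$. Then there are integers $n,s\geq 3$ with $n\equiv 1 \pmod q$ and a factorization $A^{-1}=t_s\cdots t_1$ in which each $t_i$ is of the form $t_h(\pm q/n)$ with $h\in\{f_1,f_2\}$.
\end{lemma}

\begin{proof}
We write matrices in the basis $(f_1,f_2)$, so that $t_{f_1}(-x)=\smat{1}{x}{0}{1}$ and $t_{f_2}(x)=\smat{1}{0}{x}{1}$. The matrix $\smat{a}{b}{c}{d}$ of $A^{-1}$ still lies in $\Gamma(q^2)$. In particular, $a\neq 0$ and $y=(a-1)/q$ is a multiple of $q$. We have
$$
\mat{a}{b}{c}{d}=\mat{1}{0}{(c-y)/a}{1}\mat{1}{q}{0}{1}\mat{1}{0}{y}{1}\mat{1}{(b-q)/a}{0}{1}.
$$
Indeed, both sides have determinant $1$, the same first row, and the same first column. Set $n=a^2(1+q)$. The four parameters on the right are integer multiples of $q/n$, so each factor is a product of transvections of the required form. The second factor alone contributes $n\geq 3$ of them.
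\end{proof}

\subsection{TQFTs}\label{sect-tqft}
A \emph{TQFT} over a field $\kk$ is a symmetric monoidal functor $Z$ from the category of closed surfaces and 3-dimensional cobordisms (up to diffeomorphism relative to the boundary) to the category of $\kk$-vector spaces. TQFTs of other dimensions are defined in the same way. We use the following standard consequences of the definition (see \cite{At}).

The spaces $Z(F)$ are finite-dimensional. For an orientation-preserving diffeomorphism $\varphi$ of a closed surface $F$, let $\Cyl(\varphi)$ be the cobordism $F\times[0,1]$ whose outgoing boundary is identified with $F$ by $(x,1)\mapsto\varphi(x)$. Then $\varphi\mapsto Z(\varphi)=Z(\Cyl(\varphi))$ is a representation of the mapping class group of $F$. The \emph{closure} $\widehat W$ of a cobordism $W\co F\to F$ is obtained by gluing its two ends, and
\begin{equation}\label{eq-trace}
Z(\widehat W)=\tr\, Z(W).
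\end{equation}
The closure of $\Cyl(\varphi)$ is the mapping torus of $\varphi$. For $A\in\Gamma$, we denote by $M_A$ the mapping torus of $A\co\T\to\T$.

\subsection{Example of locally conjugate matrices}\label{sect-local}
We say that $A,B\in\Gamma$ are \emph{locally conjugate} if their images in $\SL_2(\Z/n\Z)$ are conjugate for every $n\geq 1$. Such matrices need not be conjugate in $\GL_2(\Z)$, as was observed by Stebe \cite{St}. The following family is a variant of the one in \cite{Fu1}. For coprime positive integers $u$ and $w$, set
$$
A_{u,w}=\mat{1}{u^2}{w^2}{1+u^2w^2}.
$$

\begin{lemma}\label{lem-local}
\begin{enumerate}
\item[(a)] If every prime divisor of $w$ is congruent to $1$ modulo $4$, then $A_{u,w}$ is locally conjugate to $\smat{0}{-1}{1}{2+u^2w^2}$.
\item[(b)] For $e\geq 0$, the isomorphism class of the group $\pi_1(M_{A_{u,w}})\times\Z^e$ determines $\min(u,w)$.
\end{enumerate}
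\end{lemma}

\begin{proof}
Set $A=A_{u,w}$, $b=u^2$, and $c=w^2$. For $v=(x,y)$, let
$$
Q_A(v)=\det(v,Av)=cx(x+by)-by^2=cx^2+by(cx-y).
$$
We begin with (a). By the Chinese remainder theorem, it suffices to conjugate the two matrices in $\SL_2(\Z_p)$ for every prime $p$. If $v\in\Z_p^2$ satisfies $Q_A(v)=1$, then the basis $(v,Av)$ provides such a conjugation. When $p$ does not divide $w$, take $v=e_1/w$. Otherwise $u$ is a unit of $\Z_p$ and $-1$ has a square root $i\in\Z_p$, and we take $v=ie_2/u$.

We turn to (b). The group is $G=(\Z^2\rtimes_A\Z)\times\Z^e$. Since $\det(A-1)\neq 0$, the subgroup $\Z^2$ consists of the elements having finite order in the abelianization of $G$. The group $G$ acts on it through the infinite cyclic group generated by $A$. Thus $G$ determines $A$ up to inversion and conjugation in $\GL_2(\Z)$. These operations change $Q_A$ only by a sign and a change of basis, so $G$ determines the minimum of $|Q_A|$ on $\Z^2\setminus\{0\}$.

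It remains to see that this minimum is $\min(b,c)$. We have $Q_A(e_1)=c$ and $Q_A(e_2)=-b$. The form $Q_A$ is invariant under the maps sending $(x,y)$ to $(-x-by,y)$, to $(x,cx-y)$, and to $(-x,-y)$. Among the non-zero vectors with a given value of $Q_A$, pick one with $|x|+|y|$ minimal and $x\geq 0$. If $xy=0$, then $|Q_A(x,y)|\geq\min(b,c)$. If $x>0$ and $y>0$, then $|cx-y|\geq y$ forces $cx-y>0$, and so $Q_A(x,y)\geq c$. If $x>0>y$, then $|x+by|\geq x$ forces $x+by<0$, and so $Q_A(x,y)\leq -b$.
\end{proof}

\section{Chain diagrams and their tensors}\label{sec-chains}

\subsection{Chain diagrams}
A \emph{surgery triple} is a triple $c=(h,n,q)$ where $h\in\Z^2$ is primitive and $n,q$ are coprime integers with $n\geq 1$. It is \emph{$N$-negligible} if
$$
q\equiv 0 \pmod N \mand n\equiv 1\pmod q .
$$
A \emph{chain diagram} is a tuple $D=(A;c_1,\dots,c_s)$ formed by a matrix $A\in\Gamma$ and a finite sequence of surgery triples. It is \emph{$N$-negligible} if all its triples are.

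\subsection{Chain diagrams and 3-manifolds}\label{sect-manifolds}
Let $h\in\Z^2$ be primitive. Pick a straight closed curve of class $h$ in $\T\times\{1/2\}$ and a tubular neighborhood of it in $\T\times[0,1]$ which is invariant under the translations along $h$. Denote by $X_h$ the complement of the interior of this tube. On the boundary of the tube, let $\lon$ be the longitude parallel to $h$ in the level torus, and let $\mer$ be the meridian, oriented so that $(\mer,\lon)$ is a positive basis. For $v\in\Z^2$, let $v^-$ and $v^+$ be the classes in $H_1(X_h)$ of $v\times\{0\}$ and $v\times\{1\}$. The group $H_1(X_h)$ is free with basis $e_1^-,e_2^-,\mer$, and
$$
\lon=h^-=h^+, \qquad v^-=v^+ +\det(h,v)\,\mer .
$$
(For $h=e_1$ and $v=e_2$, the last relation is the boundary of a punctured vertical annulus. The general case follows by linearity and the action of $\Gamma$.)

To a surgery triple $c=(h,n,q)$ we associate the cobordism $C(c)\co\T\to\T$ obtained by gluing to $X_h$ a solid torus with meridian $n\mer+q\lon$. Let $\Lambda$ be a subring of $\Q$ in which $n$ is invertible. Then each end of $C(c)$ induces an isomorphism $\Lambda^2\to H_1(C(c);\Lambda)$, and in this group
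\begin{equation}\label{eq-homology}
\mer=-\frac{q}{n}\,\lon \mand v^-=\bigl(t_h(q/n)v\bigr)^+ .
\end{equation}
To a chain diagram $D=(A;c_1,\dots,c_s)$ we associate the closure $M_D$ of the cobordism
$$
\Cyl(A)\circ C(c_s)\circ\cdots\circ C(c_1).
$$
Thus $M_D$ is obtained from $M_A$ by Dehn surgeries on curves lying in distinct fibers.

\subsection{Filling pairs}
Let $\sss$ be a symmetric monoidal category with unit object $\un$. Let $V$ be an object of $\sss$ having a dual, so that endomorphisms of $V$ have traces in $\End_\sss(\un)$, and let $\rho\co\Gamma\to\Aut_\sss(V)$ be a group homomorphism. A \emph{filling pair} for $\rho$ is a pair of morphisms $(\psi\co V\otimes V\to V,\ \Omega\co\un\to V)$ such that:
\begin{enumerate}
\item[(FP1)] $\rho(U)\,\Omega=\Omega$;
\item[(FP2)] $\psi(\Omega\otimes\id_V)=\id_V$.
\end{enumerate}

\subsection{Tensors associated to chain diagrams}\label{sect-tensors}
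Fix, for each primitive $h\in\Z^2$, a matrix $G_h\in\Gamma$ with $G_he_1=h$. Given a filling pair $(\psi,\Omega)$ and a surgery triple $c=(h,n,q)$, pick $P\in\Gamma$ with $Pe_1=(n,q)$ and set
$$
K(c)=\rho(G_h)\,\psi\bigl(\rho(P)\Omega\otimes\rho(G_h)^{-1}\bigr)\co V\to V .
$$
The stabilizer of $e_1$ in $\Gamma$ is generated by $U$, so (FP1) shows that $K(c)$ does not depend on $P$. For a chain diagram $D=(A;c_1,\dots,c_s)$, set
$$
K(D)=\tr\bigl(\rho(A)K(c_s)\cdots K(c_1)\bigr)\in\End_\sss(\un).
$$
A symmetric monoidal functor carries filling pairs to filling pairs and is compatible with the scalars $K(D)$. We will apply this to extension of scalars along homomorphisms of commutative rings.

\begin{lemma}\label{lem-negligible}
Assume that $\rho(U)^N=\id_V$. Then $K(D)=\tr\,\rho(A)$ for every $N$-negligible chain diagram $D=(A;c_1,\dots,c_s)$.
\end{lemma}

\begin{proof}
Let $c=(h,n,q)$ be $N$-negligible and write $n=1+aq$. The matrix $P=U^aL^q$ sends $e_1$ to $(n,q)$, and
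$$
\rho(P)\Omega=\rho(U)^a\rho(L)^q\,\Omega\overset{(i)}{=}\rho(U)^a\,\Omega\overset{(ii)}{=}\Omega .
$$
Equality $(i)$ holds because $L^q\in E(N)$, and $(ii)$ is (FP1). By (FP2), we get $K(c)=\id_V$.
\end{proof}

\subsection{Examples}\label{sect-examples}
1) Let $H$ be a commutative and cocommutative Hopf algebra in $\sss$ having a dual, an integral $I\co\un\to H$, and a cointegral $\lambda\co H\to\un$ with $\lambda I=1$. Integer matrices act on $V=H\otimes H$ through convolution powers. In Sweedler's notation, $\rho(U)(x\otimes y)=xy_{(1)}\otimes y_{(2)}$, which is the handle slide operator of \cite[Axiom (GP2)]{KV}. The formulas
$$
\Omega=I\otimes 1 \mand \psi(x\otimes y\otimes x'\otimes y')=\lambda(xy'_{(1)})\,yx'\otimes y'_{(2)}
$$
define a filling pair. If $H$ is the exterior super Hopf algebra on two odd primitive generators over a field of characteristic zero, then $\rho(U)$ has infinite order. So the hypothesis of Lemma~\ref{lem-negligible} does not follow from the axioms. We will secure it by changing the category.

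2) Let $Z$ be a TQFT over $\kk$. Set $V=Z(\T)$ and $\rho(A)=Z(A)$. Identify $\T$ with the boundary of the tube in $X_{e_1}$ by $(e_1,e_2)\mapsto(\mer,\lon)$. Then $X_{e_1}$ is a cobordism $\T\amalg\T\to\T$ whose first input is the tube, and we set $\psi=Z(X_{e_1})$. Let $\Omega$ be the value of $Z$ on the solid torus with boundary $\T$ and meridian $e_1$. Axiom (FP1) holds because $U$ extends over this solid torus, and (FP2) holds because the trivial filling of $X_{e_1}$ is $\T\times[0,1]$. By functoriality and \eqref{eq-trace},
\begin{equation}\label{eq-KZ}
K(c)=Z(C(c)), \qquad K(D)=Z(M_D), \qquad \tr\,\rho(A)=Z(M_A).
\end{equation}

\section{Filling pairs and invariants of torus bundles}\label{sec-main}

\subsection{The main result}

\begin{theorem}\label{thm-main}
Let $Z$ be a 3-dimensional TQFT over a field of characteristic zero. If $A,B\in\SL_2(\Z)$ are locally conjugate, then $Z(M_A)=Z(M_B)$.
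\end{theorem}

The proof is given in Section~\ref{sect-proof-main}. By Lemma~\ref{lem-local}, the theorem applies to the matrices $A_{2,5}$ and $A_{10,1}$ displayed in \eqref{eq-pair}, whose torus bundles have non-isomorphic fundamental groups. More generally:

\begin{corollary}\label{cor-main}
For all $e\geq 0$ and $r\geq 1$, there are $2^{r-1}$ closed aspherical manifolds of dimension $3+e$ with pairwise non-isomorphic fundamental groups such that every $(3+e)$-dimensional TQFT over a field of characteristic zero takes the same value on all of them.
\end{corollary}

\begin{proof}
Take a product of $r$ distinct primes congruent to $1$ modulo $4$. It has $2^{r-1}$ factorizations $uw$ with $u<w$. By Lemma~\ref{lem-local}, the matrices $A_{u,w}$ are pairwise locally conjugate, and the manifolds $M_{A_{u,w}}\times(S^1)^e$ have pairwise non-isomorphic fundamental groups. If $Z$ is a $(3+e)$-dimensional TQFT, apply Theorem~\ref{thm-main} to the 3-dimensional TQFT $W\mapsto Z(W\times(S^1)^e)$.
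\end{proof}

\subsection{Galois symmetry and congruence}
Theorem~\ref{thm-main} rests on two results. The first is topological.

\begin{theorem}\label{thm-galois}
Let $Z$ be a 3-dimensional TQFT over a field of characteristic zero. There is an integer $N_0\geq 1$ with the following property. For every $N\geq 1$, every prime $\kappa$ not dividing $N_0$, and every $A\in\Gamma(N^2\kappa^2)$, there are $N$-negligible chain diagrams
$$
D=(A;c_1,\dots,c_s) \mand D'=(A^{[\kappa]};c_1',\dots,c_s')
$$
such that $Z(M_D)$ and $Z(M_{D'})$ are algebraic integers with the same minimal polynomial over $\Q$.
\end{theorem}

The second concerns the modular group alone.

\begin{theorem}\label{thm-cong}
Let $\rho\co\Gamma\to\GL_m(\mathbb F)$ be a representation over a field $\mathbb F$ whose characteristic is zero or greater than $m$. Let $N$ be a positive multiple of $4$ with $\rho(U)^N=1$. Assume that, for all but finitely many primes $\kappa$,
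\begin{equation}\label{eq-hyp}
A\in\Gamma(N^2\kappa^2)\ \text{ and }\ A^{[\kappa]}\in E(N) \quad\Longrightarrow\quad \tr\,\rho(A)=m .
\end{equation}
Then $\Gamma(N^3)$ acts trivially on every composition factor of $\rho$. In particular, $\tr\,\rho$ is a class function on $\SL_2(\Z/N^3\Z)$.
\end{theorem}

\subsection{Remarks}
1) Let $Z$ be a TQFT in characteristic zero such that $Z(U)$ has finite order. Then Lemma~\ref{lem-negligible} and Theorem~\ref{thm-galois} give \eqref{eq-hyp} over the ground field itself. So every composition factor of $Z(\T)$ has a congruence subgroup as its kernel. For the theories coming from spherical fusion categories, this recovers the congruence property of \cite{NS} by a different argument.

2) Dijkgraaf--Witten theories, or equivalently the Kuperberg invariants of group algebras, count homomorphisms from the fundamental group to finite groups. Hence two 3-manifolds on which all TQFTs agree have fundamental groups with the same finite quotients. This explains why the examples are of an arithmetic nature.

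3) We make no claim about TQFTs in positive characteristic or with values in super vector spaces. Characteristic zero is used for the Galois conjugation in Theorem~\ref{thm-galois}. The use of traces rather than supertraces is needed in Theorem~\ref{thm-cong}, where eigenvalues are recovered from power sums.

\subsection{Proof of Theorem~\ref{thm-main}}\label{sect-proof-main}
Let $\kk$ be the ground field, let $V$, $\rho$, $\psi$, $\Omega$ be as in Example~\ref{sect-examples}(2), and set $m=\dim V$. Suppose that the element
$$
x=Z(M_A)-Z(M_B)=\tr\,\rho(A)-\tr\,\rho(B)
$$
is non-zero. Pick a basis of $V$, and let $R\subset\kk$ be the subring generated by $x^{-1}$ and by the entries of $\rho(U)^{\pm1}$, $\rho(L)^{\pm1}$, $\psi$, and $\Omega$. Then $\rho$ and the filling pair $(\psi,\Omega)$ are defined in the category of $R$-modules, on the object $R^m$. In particular, $x\in R$, and $Z(M_D)\in R$ for every chain diagram $D$ by \eqref{eq-KZ}.

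First, we pass to a finite ring. The $\Q$-algebra $R\otimes\Q$ is non-zero and finitely generated, so there is a ring homomorphism $\theta\co R\to\overline\Q$. Its image is generated by finitely many algebraic numbers. Hence there is a prime $p>m$ such that $\theta(R)$ is contained in the integral closure $\OO$ of $\Z_{(p)}$ in $\overline\Q$. The image $\bar R$ of $R$ in $\OO/p\OO$ is a finitely generated ring which is integral over $\Z/p\Z$, and so it is finite. Extension of scalars yields a representation $\bar\rho\co\Gamma\to\GL_m(\bar R)$ with a filling pair, for which the scalar associated to a chain diagram $D$ is the class of $\theta(Z(M_D))$ modulo $p\OO$. As $\GL_m(\bar R)$ is finite, there is a positive multiple $N$ of $4$ with $\bar\rho(U)^N=1$.

Second, we check \eqref{eq-hyp} for $\bar\rho$. Let $\kappa$ be a prime not dividing the integer $N_0$ of Theorem~\ref{thm-galois}, and let $C\in\Gamma(N^2\kappa^2)$ be such that $C^{[\kappa]}\in E(N)$. Let $D$ and $D'$ be the diagrams provided by Theorem~\ref{thm-galois} for the matrix $C$. By Lemma~\ref{lem-negligible}, the class of $\theta(Z(M_{D'}))$ in $\OO/p\OO$ is $\tr\,\bar\rho(C^{[\kappa]})=m$. That is,
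$$
\theta(Z(M_{D'}))\in m+p\OO .
$$
The numbers $\theta(Z(M_D))$ and $\theta(Z(M_{D'}))$ are roots of the same irreducible polynomial over $\Q$. So an automorphism of $\overline\Q$ sends one to the other. Such an automorphism preserves the set $m+p\OO$, and therefore $\theta(Z(M_D))\in m+p\OO$. Applying Lemma~\ref{lem-negligible} to $D$, we obtain $\tr\,\bar\rho(C)=m$.

Finally, let $\mathbb F$ be the quotient of $\OO$ by a maximal ideal. It has characteristic $p>m$, and the reduction of $\bar\rho$ to $\mathbb F$ satisfies the hypotheses of Theorem~\ref{thm-cong}. Since $A$ and $B$ are conjugate in $\SL_2(\Z/N^3\Z)$, the image of $x$ in $\mathbb F$ is zero. This is impossible, because $x$ is invertible in $R$. Hence $Z(M_A)=Z(M_B)$. \qed

\section{Galois symmetry from cyclic coverings}\label{sec-galois}

In this section, $Z$ is a TQFT over a field $\kk$ of characteristic zero, and $V$, $\rho$, $\Omega$ are as in Example~\ref{sect-examples}(2). Eigenvalues are taken in an algebraic closure of $\kk$. Let $N_0$ be a positive common multiple of the orders of those eigenvalues of $\rho(L)$ which are roots of unity. We prove Theorem~\ref{thm-galois} with this value of $N_0$.

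\subsection{Eigenvalues of Dehn twists}
The determinant argument below is a form of Vafa's theorem \cite{Va}, and is well known for representations of mapping class groups (see \cite{AS}).

\begin{claim}\label{claim-twist}
Let $\tau$ be a Dehn twist of a closed connected surface $F$ of genus at least $3$. Then the eigenvalues of $Z(\tau)$ are $N_0$-th roots of unity.
\end{claim}

\begin{proof}
Let $\gamma\subset F$ be the curve of the twist. We may assume that it does not bound a disk. The exterior of $\gamma\times\{1/2\}$ in $F\times[0,1]$ is a cobordism $\T\amalg F\to F$, where $e_1$ and $e_2$ are identified with the meridian $\mer$ and the surface longitude $\lon$. It defines a linear map $\Phi\co V\to\End(Z(F))$. Up to replacing $\tau$ by its inverse, filling along the slope $\mer+j\lon$ gives $\Cyl(\tau^j)$ for all $j\in\Z$ (see \cite{Li}). Thus
$$
Z(\tau)^j=\Phi\bigl(\rho(L)^j\,\Omega\bigr).
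$$
Consequently, the characteristic polynomial of $\rho(L)$ annihilates $Z(\tau)$, and every eigenvalue $\zeta$ of $Z(\tau)$ is an eigenvalue of $\rho(L)$.

Cutting $F$ along $\gamma$ produces a component $F'$ of genus at least $2$. The mapping class group of $F'$ (relative to the boundary) maps to that of $F$, and $\tau$ is the image of a boundary twist, which is central. So this group preserves the generalized eigenspace of $Z(\tau)$ for $\zeta$, and the determinant on this space is a character. The abelianization of the mapping class group of a surface of genus at least $2$, with any number of boundary circles, is trivial or cyclic of order $10$ (see \cite{Ko}). Hence $\zeta$ is a root of unity, and $\zeta^{N_0}=1$.
\end{proof}

\subsection{Fibrations}
The next claim is a case of the classical fibering criterion for graph manifolds (see \cite{EN}). We include a proof because we need to control the monodromy.

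\begin{claim}\label{claim-fiber}
Let $D=(A;c_1,\dots,c_s)$ be a chain diagram with $s\geq 3$ and $c_i=(h_i,n_i,q_i)$, where $n_i\geq 2$ for all $i$. Let $\xi\in H^1(M_D;\Z)$ be a primitive class whose value $\nu_i$ on the longitude $\lon$ of $C(c_i)$ is non-zero for all $i$. Set $\nu=|\nu_1\cdots\nu_s|$. Then $\xi$ is the class of a fibration $M_D\to\R/\Z$ whose fiber $F$ is connected of genus at least $3$ and whose monodromy $\varphi$ is such that $\varphi^\nu$ is isotopic to a product of powers of Dehn twists about disjoint curves.
\end{claim}

\begin{proof}
Write $M_D$ as the union of the pieces $C_i=C(c_i)$ and of collars $\T\times[0,1]$ joining consecutive pieces, one of which is $\Cyl(A)$. All gluing maps are linear. The translations along $h_i$ define a free action of $\R/\Z$ on $X_{h_i}$. Its orbits on the tube have class $\lon$, which meets the meridian of the filling $n_i$ times. So the action extends to a locally free action on $C_i$, whose quotient is an annulus with one cone point of order $n_i$. Let $Y_i$ be the generating vector field and let $(\alpha_t)_t$ be its flow.

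Represent $\xi$ by a closed 1-form $\omega$ which, near each collar, is the pullback of a form on $\T$ with constant coefficients. Near $\partial C_i$, this form is invariant under the action and $\omega(Y_i)=\nu_i$. Averaging $\omega$ over the action on $C_i$ adds to it the differential of the function
$$
\int_0^1\!\!\int_0^t\alpha_u^*\bigl(\omega(Y_i)\bigr)\,du\,dt ,
$$
which equals the same constant $\nu_i/2$ near both components of $\partial C_i$. So we may assume, without changing its cohomology class, that $\omega$ is invariant on every $C_i$. By Cartan's formula, $\omega(Y_i)$ is then constant on $C_i$, equal to $\nu_i$.

Define a vector field $Y$ on $M_D$ as follows. On $C_i$, set $Y=Y_i/\nu_i$. On each collar, take a convex interpolation between the constant vector fields on $\T$ given at its two ends. Then $\omega(Y)=1$ everywhere. Hence $\omega$ is the differential of a fibration $M_D\to\R/\Z$. Its fiber $F$ is connected since $\xi$ is primitive, and the time-one flow of $Y$ restricts to a monodromy $\varphi$ of $F$. The time-$\nu$ flow is the identity on every $C_i$, and $F$ meets each collar in a disjoint union of annuli. So $\varphi^\nu$ is supported in disjoint annuli, and is therefore isotopic to a product of powers of the Dehn twists about their cores.

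The surface $F\cap C_i$ is an orbifold covering of degree $|\nu_i|$ of the quotient of $C_i$. Its Euler characteristic is thus the negative integer $|\nu_i|(1/n_i-1)$. Hence $\chi(F)\leq -s\leq -3$, and $F$ has genus at least $3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-galois}}
Let $N$, $\kappa$, and $A$ be as in the statement. Apply Lemma~\ref{lem-factor} with
$$
q=N\kappa, \qquad f_1=(1,1), \qquad f_2=(0,1).
$$
We obtain $n,s\geq 3$ with $n\equiv 1\pmod{N\kappa}$, vectors $h_i\in\{f_1,f_2\}$, and signs $\epsilon_i$ such that the transvections $t_i=t_{h_i}(\epsilon_iN\kappa/n)$ satisfy
\begin{equation}\label{eq-holonomy}
A\,t_s\cdots t_1=1 .
\end{equation}
The second coordinate of $h_i$ is $1$, so $h_i'=\kappa g_\kappa^{-1}h_i$ is a primitive vector of $\Z^2$. Set
$$
c_i=(h_i,n,\epsilon_iN\kappa) \mand c_i'=(h_i',n,\epsilon_iN).
$$
The chain diagrams $D=(A;c_1,\dots,c_s)$ and $D'=(A^{[\kappa]};c_1',\dots,c_s')$ are $N$-negligible. Denote by $\xi_0$ the second coordinate function on $\Z^2$.

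\begin{claim}\label{claim-class}
There are a primitive class $\xi\in H^1(M_D;\Z)$ and an integer $a$ prime to $\kappa$ such that, modulo $\kappa$, the class $\xi$ restricts to $a\xi_0$ on both ends of every $C(c_i)$ and vanishes on the meridian $\mer$ of every $X_{h_i}$.
\end{claim}

\begin{proof}
Let $\Lambda=\Z_{(\kappa)}$. Each $t_i$ lies in $\SL_2(\Lambda)$ and is congruent to $1$ modulo $\kappa$. Consider the linear forms $\xi_i=\xi_0t_1^{-1}\cdots t_i^{-1}$ on $\Lambda^2$, which are all congruent to $\xi_0$. By \eqref{eq-homology}, the forms $\xi_{i-1}$ and $\xi_i$ are the restrictions to the incoming and outgoing ends of a class in $H^1(C(c_i);\Lambda)$, and this class takes on $\mer$ a value divisible by $\kappa$. By \eqref{eq-holonomy}, we have $\xi_s=\xi_0A$, so $\xi_s$ and $\xi_0$ are the restrictions to the incoming and outgoing ends of a class on $\Cyl(A)$. By the Mayer--Vietoris sequence, all these classes are restrictions of a class in $H^1(M_D;\Lambda)=H^1(M_D;\Z)\otimes\Lambda$. It is non-zero modulo $\kappa$, so its product with a suitable unit of $\Lambda$ is a primitive integral class.
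\end{proof}

\begin{claim}\label{claim-cover}
The $\kappa$-fold cyclic covering of $M_D$ defined by $\xi$ modulo $\kappa$, with the lifted orientation, is diffeomorphic to $M_{D'}$.
\end{claim}

\begin{proof}
The kernel of $\xi_0$ modulo $\kappa$ is $g_\kappa\Z^2$. By Claim~\ref{claim-class}, the restriction of the covering to $X_{h_i}$ is therefore induced by the orientation-preserving covering
$$
g_\kappa\times\id\co\T\times[0,1]\to\T\times[0,1].
$$
As $\xi_0(h_i)=1$, the preimage of the surgery curve is a single straight curve of class $h_i'$. So $X_{h_i}$ is covered by $X_{h_i'}$, and the basis $(\mer',\lon')$ on the tube of $X_{h_i'}$ projects to $(\mer,\kappa\lon)$. The solid torus filling $X_{h_i}$ is covered by a single solid torus. The meridian of the latter projects to $n\mer+\epsilon_iN\kappa\,\lon$, and so it is $n\mer'+\epsilon_iN\lon'$. Thus $C(c_i)$ is covered by $C(c_i')$. Similarly, $\Cyl(A)$ is covered by $\Cyl(g_\kappa^{-1}Ag_\kappa)=\Cyl(A^{[\kappa]})$. The gluing maps between consecutive lifted pieces differ from the identity by deck transformations of $g_\kappa\co\T\to\T$. These are translations, hence isotopic to the identity.
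\end{proof}

We can now conclude. By Claim~\ref{claim-class}, the value $\nu_i$ of $\xi$ on the longitude of $C(c_i)$ is congruent to $a\xi_0(h_i)=a$ modulo $\kappa$. So Claim~\ref{claim-fiber} applies, with an integer $\nu$ prime to $\kappa$. Let $F$ and $\varphi$ be the resulting fiber and monodromy, with $F$ oriented so that $M_D$ is the mapping torus of $\varphi$. Dehn twists about disjoint curves commute, so Claim~\ref{claim-twist} shows that the eigenvalues of $Z(\varphi)^\nu$ are $N_0$-th roots of unity. Hence the eigenvalues $\zeta_1,\dots,\zeta_k$ of $Z(\varphi)$, listed with multiplicities, are $(\nu N_0)$-th roots of unity. The covering in Claim~\ref{claim-cover} is the mapping torus of $\varphi^\kappa$. By \eqref{eq-trace},
$$
Z(M_D)=\zeta_1+\cdots+\zeta_k \mand Z(M_{D'})=\zeta_1^\kappa+\cdots+\zeta_k^\kappa .
$$
Since $\kappa$ is prime to $\nu N_0$, raising roots of unity to the power $\kappa$ defines an automorphism of the $(\nu N_0)$-th cyclotomic field. So these two algebraic integers have the same minimal polynomial. \qed

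\section{Congruence from Galois symmetry}\label{sec-cong}

In this section, $\rho$, $m$, and $N$ are as in Theorem~\ref{thm-cong}. Note that $E(N)$ is contained in the kernel of $\rho$.

\subsection{A choice of primes}

\begin{claim}\label{claim-primes}
Let $A=\smat{a}{b}{c}{d}\in\Gamma(N^3)$ with $a<0$, and let $\ell$ be a prime. Then there are infinitely many primes $\kappa$ for which one can find $B\in E(N)A$ and a positive integer $r$ prime to $\ell$ such that the lower left entry of $B$ is divisible by $\kappa$,
$$
B^{[\kappa]}\in E(N), \mand B^r\in\Gamma(N^2\kappa^2).
$$
\end{claim}

\begin{proof}
Write $c=N^2c_0$. Then $c_0$ is prime to $a$. We first show that there are a sign $\epsilon$ and infinitely many primes $\kappa$ such that
\begin{equation}\label{eq-primes}
\kappa\equiv\epsilon c_0\pmod a \quad\text{and the order of $a$ modulo $\kappa$ is prime to $\ell$.}
\end{equation}
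We use Dirichlet's theorem on primes in arithmetic progressions, in three cases.

If $\ell$ is odd and does not divide $a$, take $\epsilon=1$ and primes $\kappa$ with $\kappa\equiv c_0\pmod a$ and $\kappa\equiv-1\pmod\ell$. If $\ell$ is odd and divides $a$, choose $\epsilon$ with $\epsilon c_0\not\equiv 1\pmod\ell$ and take primes $\kappa\equiv\epsilon c_0\pmod a$. In both cases $\ell$ does not divide $\kappa-1$, which gives \eqref{eq-primes}.

Suppose now that $\ell=2$. Since $a<0$ and $a\equiv 1\pmod 4$, we have $|a|\equiv 3\pmod 4$, and the Jacobi symbol $\bigl(\frac{-1}{|a|}\bigr)$ equals $-1$. Choose $\epsilon$ with $\bigl(\frac{\epsilon c_0}{|a|}\bigr)=1$, and take primes $\kappa$ with $\kappa\equiv\epsilon c_0\pmod a$ and $\kappa\equiv 3\pmod 4$. Then
$$
\Bigl(\frac{a}{\kappa}\Bigr)\overset{(i)}{=}-\Bigl(\frac{|a|}{\kappa}\Bigr)\overset{(ii)}{=}\Bigl(\frac{\kappa}{|a|}\Bigr)\overset{(iii)}{=}1 .
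$$
Equality $(i)$ holds because $\kappa\equiv 3\pmod 4$, $(ii)$ is quadratic reciprocity, and $(iii)$ comes from the choice of $\epsilon$. So the order of $a$ modulo $\kappa$ divides the odd number $(\kappa-1)/2$.

Let $\kappa$ be a prime satisfying \eqref{eq-primes} and not dividing $\ell N$. Pick $j\in\Z$ with $c_0+ja=\epsilon\kappa$ and set
$$
B=L^{N^2j}A=\mat{a}{b}{\epsilon N^2\kappa}{d'}\in E(N)A\cap\Gamma(N^2).
$$
Since $a\equiv 1\pmod{N^3}$, we can write $a=1+\epsilon N^2y$ with $y$ divisible by $N$. The integer $b'=\kappa b-yd'$ is also divisible by $N$, and
$$
U^{-y}B^{[\kappa]}=\mat{1}{b'}{\epsilon N^2}{d'}=L^{\epsilon N^2}U^{b'}.
$$
Hence $B^{[\kappa]}\in E(N)$.

Let $o$ be the order of $a$ modulo $\kappa$. Modulo $\kappa$, the matrix $B$ is upper triangular with diagonal entries $a$ and $a^{-1}$. So $B^o$ is unipotent modulo $\kappa$, which gives $B^{o\kappa}\in\Gamma(\kappa)$ and then $B^{o\kappa^2}\in\Gamma(\kappa^2)$. The integer $r=o\kappa^2$ is prime to $\ell$. As $B\in\Gamma(N^2)$ and $\kappa$ does not divide $N$, we have $B^r\in\Gamma(N^2\kappa^2)$.
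\end{proof}

\subsection{Proof of Theorem~\ref{thm-cong}}
Let $A=\smat{a}{b}{c}{d}\in\Gamma(N^3)$. We show that $\rho(A)$ is unipotent. If $c=0$, then $A=U^b\in E(N)$ and $\rho(A)=1$. If $c\neq 0$, we multiply $A$ on the left by a power of $U^{N^3}$, which does not change $\rho(A)$, to arrange that $a<0$.

Let $\ell$ be a prime. Take $\kappa$, $B$, and $r$ as in Claim~\ref{claim-primes}, with $\kappa$ so large that \eqref{eq-hyp} holds. For every $j\geq 1$, we have
$$
B^{rj}\in\Gamma(N^2\kappa^2) \mand (B^{rj})^{[\kappa]}=(B^{[\kappa]})^{rj}\in E(N).
$$
Since $\rho(B)=\rho(A)$, the hypothesis \eqref{eq-hyp} gives $\tr\,\rho(A)^{rj}=m$ for all $j\geq 1$. The integers $1,\dots,m$ are invertible in $\mathbb F$, so Newton's identities show that $\rho(A)^r$ is unipotent. Thus every eigenvalue of $\rho(A)$ is a root of unity of order prime to $\ell$. This holds for every prime $\ell$, and therefore $\rho(A)$ is unipotent.

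By Kolchin's theorem, the group $\Gamma(N^3)$ fixes a non-zero vector in each composition factor of $\rho$. Since $\Gamma(N^3)$ is normal in $\Gamma$, its fixed vectors form a subrepresentation, which must be the whole factor. Finally, $\tr\,\rho$ is the sum of the characters of the composition factors, and so it is a class function on $\Gamma/\Gamma(N^3)=\SL_2(\Z/N^3\Z)$. \qed

\end{document}
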